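\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\Gm}{\Gamma}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Res}{\operatorname{Res}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\title[Modular transformations and S-duality]
{Modular transformations of the instanton sums,
Baker--Akhiezer functions, and S-duality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
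\begin{abstract}
The instanton sum of the $\mathcal N=2^*$ gauge theory with group $SU(N)$
represents one-point conformal blocks of the $W_N$ algebra on the torus. We
prove the S-duality conjecture for Pestun's partition function of this theory:
the integral of the squared modulus of the blocks is modular, for all $N$, all
$b>0$, and all masses in the physical strip. At integer coupling and small
generic $b$, we express the modular transformation of the blocks themselves
through the Baker--Akhiezer function of Macdonald theory.
\end{abstract}
\maketitle

\section{Introduction}
A conformal field theory assigns a family of conformal blocks to an elliptic
curve with a marked point, and the modular group is expected to act unitarily
on their span. In a rational theory there are finitely many blocks. For the
$sl_2$ WZW model, Felder, Stevens, and Varchenko \cite{FSV} computed the
matrices of the action in a basis of elliptic hypergeometric integrals. The
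entries are values of Macdonald polynomials at roots of unity, in agreement
with Kirillov's description of the $sl_N$ case by quantum groups \cite{K}.

In a non-rational theory the blocks depend on a continuous parameter $a$. The
basic example is the $W_N$ algebra with central charge
$(N-1)(1+N(N+1)(b+b^{-1})^2)$, $b>0$. According to \cite{AGT,Wy}, its blocks on
the torus with one semi-degenerate insertion are given by Nekrasov's instanton
sum \cite{N1,NO} for the $\mathcal N=2^*$ theory, that is, the $\mathcal N=4$
Yang--Mills theory with group $SU(N)$ deformed by a mass. The integral over $a$
of the squared modulus of the blocks is Pestun's partition function of this
theory on the four-sphere \cite{P} or, for $b\ne1$, on an ellipsoid \cite{HH}.
The modulus $\tau$ of the curve becomes the coupling constant. S-duality of
Yang--Mills theory thus predicts that an explicit integral of an explicit series
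in $e^{2\pi i\tau}$ is covariant under $\tau\mapsto-1/\tau$.

For $N=2$ this is the modular invariance of Liouville theory. It was deduced
from crossing symmetry in \cite{HJS}. It follows rigorously from the
probabilistic construction \cite{GKRV} and the identification of the blocks
\cite{FL}, see also \cite{BGKRX}. For $N\ge3$ the prediction is supported by
expansions at large $a$ \cite{BFFLM}, and the kernel of the transformation is
expected to be an eigenfunction of the Macdonald--Ruijsenaars operators
\cite{HLP,BKK}. We know of no earlier proof for $N\ge3$.

We prove the prediction for all $N$. Let $I(\tau,-\bar\tau)$ be Pestun's
integral with the abelian factor removed, and let $w$ be its weight, both
defined in Sect.~2. Theorem \ref{main} states that
\[
(\Im\tau)^{w}\,I(\tau,-\bar\tau)\quad\text{is invariant under }
\mathrm{SL}(2,\Z).
\]
Convergence of the series and of the integral is part of the statement. As a
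consequence, for real mass the modular group acts unitarily on the Hilbert
space spanned by the blocks.

The proof has two steps. Write $\hbar=b^2$ and let $k\hbar$ be the mass. If $k$
is an integer and $\hbar$ is small, we characterize the blocks by their residues
and their growth. Chalykh's Baker--Akhiezer function \cite{Ch} obeys the same
residue conditions, and we deduce that it is the kernel of the modular
transformation. This is a counterpart of the formula of \cite{FSV} with
continuous spectrum and in arbitrary rank. In the second step we expand Pestun's
integral in powers of $\hbar$. The coefficients are essentially polynomials in
$k$, so their modularity extends from integers to all $k$. We then show that the
expansion determines the integral.

The residue formula is due to Poghossian \cite{Po} and Fateev--Litvinov
\cite{FL} for $N=2$, and to Sysoeva and Bykov \cite{SB} in general. We include a
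proof based on Nekrasov's Dyson--Schwinger equation \cite{N2}. Nemkov \cite{Ne}
observed for $N=2$ that the poles of the kernel match those of the blocks. The
cancellation of residues in Lemma \ref{shift} follows Chalykh and Etingof
\cite{CE}. Convergence of instanton sums is studied in \cite{FM,LF}.

\section{Conformal Blocks on the Torus}
Let $N\ge2$ and $V=\{a\in\R^N\mid\sum a_i=0\}$. Let $R=\{e_i-e_j\}$ be the root
system, $R_+$ the set of positive roots, $\rho$ their half-sum, and $W=S_N$.
Write $a_\al=(a,\al)$. A function of the differences $a_i-a_j$ is regarded as a
function on $V_\C$ or on $\C^N$. Let $\hbar>0$ and $k\in\C$. Denote
\begin{gather*}
m=k\hbar,\qquad Q=1+\hbar,\qquad M=k(Q-m),\qquad d=|R_+|,\qquad
w=\frac{N-1}{2}+dM,\\
\varphi(E)=\frac{(E-m)(Q-E-m)}{E(Q-E)}=1-\frac{\hbar M}{E(Q-E)}.
\end{gather*}
The usual equivariant parameters are $\epsilon_1=\hbar$ and $\epsilon_2=1$. By
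homogeneity this is no restriction. The letters $C,c$ denote positive constants.

Let $\la=(\la^1,\dots,\la^N)$ be a sequence of partitions. For a box
$\square=(x,y)$ of $\la^i$, where $1\le y\le\la^i_x$, and for $1\le j\le N$, put
\[
E_{ij}(\square)=a_i-a_j-\hbar L+A+1,\qquad
A=\la^i_x-y,\qquad L=(\la^j)'_y-x.
\]
The integers $A$ and $L$ are the arm and the leg. For $\Im\tau>0$ let
$q=e^{2\pi i\tau}$. The instanton sum is
\begin{equation}\label{Z}
Z=\sum_{n\ge0}q^nZ_n,\qquad
Z_n=\sum_{|\la|=n}\ \prod_{i,j=1}^N\ \prod_{\square\in\la^i}
\varphi(E_{ij}(\square)).
\end{equation}
It is $W$-invariant in $a$. For $N=1$ it equals $\prod_{n\ge1}(1-q^n)^{M-1}$
\cite{CO}. Introduce the conformal block $F$ by
\[
H(a,\tau)=Z\prod_{n\ge1}(1-q^n)^{N(1-M)},\qquad
F(a,\tau)=e^{-\pi i\tau(a,a)/\hbar}H(a,\tau).
\]
When all $|\Im a_\al|$ tend to infinity, the factors with $i\ne j$ in \eqref{Z}
tend to $1$. Hence every coefficient of the $q$-series $H-1$ tends to zero.

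Let $\Gm_2$ be the Barnes double gamma function with periods $\hbar$ and $1$,
and let $\Upsilon(x)^{-1}=\Gm_2(x)\Gm_2(Q-x)$. Then
$\Upsilon(x+\hbar)=\Upsilon(x)\Gm(x)/\Gm(1-x)$. For $0<\Re m<Q$, Pestun's
measure is $\prod_{\al\in R}\Upsilon(a_\al)/\Upsilon(m+a_\al)$. By the
functional equation and the integral representation of $\Gm_2$, it equals, up
to a factor independent of $a$,
\begin{equation}\label{mu}
\mu(a)=G(a)\prod_{\al\in R}\frac{\Gm(k+a_\al/\hbar)}{\Gm(a_\al/\hbar)},
\end{equation}
where
\begin{equation}\label{G}
\begin{gathered}
\log G(a)=-\sum_{\al\in R_+}\int_0^\infty
\frac{(2\cosh(a_\al t)-2)\,h(\hbar t)}{t\,(e^t-1)}\,dt,\\
h(t)=\frac{(1-e^{-kt})(1-e^{(k-1)t})}{1-e^{-t}}.
\end{gathered}
\end{equation}
The function $\mu$ has polynomial growth on $iV$. Define
\[
I(\tau_1,\tau_2)=\int_{iV}\mu(a)F(a,\tau_1)F(a,\tau_2)\,da,
\]
where $da$ is the Lebesgue measure. Our goal is the relation
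\begin{equation}\label{mod}
I\Bigl(-\frac1{\tau_1},-\frac1{\tau_2}\Bigr)
=(-i\tau_1)^w(-i\tau_2)^w\,I(\tau_1,\tau_2),
\end{equation}
in which $|\arg(-i\tau_j)|<\pi/2$.

\begin{remark}
By Corollary \ref{even} below, $F$ is even in $a$. Hence, for real $M$, the
integrand of $I(\tau,-\bar\tau)$ is $\mu\,|F|^2$. The partition function of
\cite{P,HH} is obtained by replacing $H$ with $Z$. Physical masses lie on the
line $\Re m=Q/2$, and the round sphere corresponds to $\hbar=1$.
\end{remark}

\section{Poles and Residues of the Conformal Blocks}
In this section $m$ is an independent variable. Thus $Z_n$ is rational in
$(a,\hbar)$ and polynomial in $m$. Put $Z_n=0$ for $n<0$.

\begin{thm}[cf. \cite{SB}]\label{poles}
\textup{(i)} The function $Z_n$ has poles only along $\hbar=0$ and along the
hyperplanes $a_\al=r\hbar+s$, where $\al\in R$, $r,s\ge1$, and $rs\le n$.

\textup{(ii)} Let $\al=e_2-e_1$, $\hat a=a-r\hbar\al$, and
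\[
R_{rs}(a)=\prod_{x=1}^r\prod_{y=1}^s\Bigl(\varphi((x-r)\hbar+y)
\prod_{j\ne1}\varphi(a_1-a_j+x\hbar+y)\Bigr).
\]
For irrational $\hbar>0$, the difference $Z_n(a)-R_{rs}(a)Z_{n-rs}(\hat a)$ is
regular at a generic point of the hyperplane $a_\al=r\hbar+s$.
\end{thm}

\begin{proof}
Use formal exponentials $[v]$, with $[v][v']=[v+v']$ and $[v]^*=[-v]$. Put
\[
P=(1-[\hbar])(1-[1]),\qquad X_\la=\sum_i[a_i]-P\sum_c[c],
\]
where $c$ runs over the contents $a_i+(x-1)\hbar+y-1$ of the boxes of $\la$.
The character formula \cite[Theorem 2.11]{NY} can be written as
\begin{equation}\label{T}
T_\la:=\sum_{i,j,\square}\bigl([E_{ij}(\square)]+[Q-E_{ij}(\square)]\bigr)
=\frac{X_\emptyset X_\emptyset^*-X_\la X_\la^*}{P^*}.
\end{equation}
Let $e_\la$ be the product of the $2N|\la|$ exponents of $T_\la$.

For $X=\sum n_v[v]$, put $p_j=\sum n_vv^j$ and $Y(z)=\prod(z-v)^{n_v}$. For
generic parameters, the function $Y_\la$ attached to $X_\la$ has simple zeros at
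the contents $c$ of addable boxes. It has simple poles at the points $c+Q$,
where $c$ is the content of a removable box. If $\la$ is obtained from $\nu$ by
adding a box of content $c$, then \eqref{T} gives
$T_\la-T_\nu=[-c]X_\nu+[c+Q]X_\la^*$. Therefore
\begin{equation}\label{box}
e_\la^{-1}\Res_{z=c+Q}Y_\la=(-1)^{N-1}e_\nu^{-1}\Res_{z=c}Y_\nu^{-1}.
\end{equation}

Fix a point $(a,\hbar)$ with $a$ real and $\hbar>0$. Let $\mathcal O$ be the
ring of rational functions regular at this point, and let
$\mathcal P=\mathcal O[p_1,p_2,\dots]$. For $f\in\mathcal P$ put
\[
\langle f\rangle_n=\sum_{|\la|=n}f(X_\la)/e_\la .
\]
Let $y_j$ be the sum of the finite residues of $(z-Q)^jY(z)$. Let $D_jf$ be the
sum of the finite residues of $(-1)^{N-1}z^jf(X-P[z])/Y(z)$. Both can be
computed at infinity, where $Y=z^N\exp(-\sum_l p_l/lz^l)$. So they belong to
$\mathcal P$, and neither $y_j$ nor the operator $D_j$ involves $a$. By
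\eqref{box},
\begin{equation}\label{DS}
\langle y_jf\rangle_n=\langle D_jf\rangle_{n-1}.
\end{equation}

Call $X_\la$ \emph{polar} if $Y_\la$ is not a polynomial at the fixed point. In
that case some $y_j(X_\la)$ is a unit of $\mathcal O$. Given finitely many polar
elements $X$, choose a linear combination $y$ of the $y_j$ which is a unit at
each of them. For $f\in\mathcal P$ put
\begin{equation}\label{f0}
f_0=f\prod_X\bigl(1-y/y(X)\bigr).
\end{equation}
Then $f_0$ vanishes at all these $X$, and $f-f_0\in y\mathcal P$.

We prove (i). If $\la\ne\emptyset$ and $c$ is its largest content, the term
$-[c+Q]$ of $X_\la$ can be cancelled only by some $[a_j]$. Suppose that the
fixed point lies on none of the listed hyperplanes. Then all $X_\la$ with
$0<|\la|\le n$ are polar. Induction using \eqref{DS} and \eqref{f0} gives
$\langle f\rangle_n\in\mathcal O$ for all $f$. By \eqref{T}, the power sums of
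the exponents of $T_\la$ are values of elements of $\mathcal P$. Hence so are
their elementary symmetric functions $c_j(T)$. Thus
\begin{equation}\label{chern}
Z_n=\sum_{j=0}^{2Nn}(-m)^{2Nn-j}\langle c_j(T)\rangle_n
\end{equation}
is regular at the point. Every unlisted hyperplane on which a denominator in
\eqref{Z} vanishes contains such a point. This proves (i).

For (ii), fix a generic real point of the hyperplane with $\hbar$ irrational.
Let $\la_0$ consist of the rectangle $\{x\le r,\ y\le s\}$ in the first place
and of empty partitions. Its contribution to $Z_{rs}$ is $R_{rs}$, and
$e_{\la_0}$ has a simple zero on the hyperplane. There $X_{\la_0}$ coincides
with $X_\emptyset(\hat a)$.

We claim that $X_\la$ is polar unless $\la$ is $\emptyset$ or $\la_0$. If it is
not polar, then $\la^j=\emptyset$ for $j\ge3$, by the argument with the largest
content. Put $t_1=[\hbar]$ and $t_2=[1]$. The first two partitions contribute
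$[a_1](1+t_1^rt_2^s-PK)$, where the polynomial $K(t_1,t_2)$ counts their boxes.
The expression in parentheses must be a sum of two monomials. Setting $t_1=1$
and then $t_2=1$, we see that it is $1+t_1^rt_2^s$ or $t_1^r+t_2^s$. This gives
the claim. Note also that $\hat a$ lies on none of the hyperplanes of (i).

Mark by a hat the averages formed with $\hat a$, and put
\[
\Lambda_n(f)=\langle f\rangle_n-e_{\la_0}^{-1}\widehat{\langle f\rangle}_{n-rs}.
\]
These functionals satisfy \eqref{DS}. Form $f_0$ using all polar elements
occurring in $\Lambda_n$. Then $\Lambda_n(f_0)=0$ unless $n=0$ or $n=rs$. The
value $\Lambda_0(f_0)$ is regular, and so is
\[
\Lambda_{rs}(f_0)=\bigl(f_0(X_{\la_0})-f_0(X_\emptyset(\hat a))\bigr)/e_{\la_0}.
\]
By induction, $\Lambda_n(f)\in\mathcal O$ for all $n$ and $f$.

Apply this to \eqref{chern}. On the hyperplane, \eqref{T} gives
$T=\hat T+T_{\la_0}$, where $\hat T$ is formed with $\hat a$. Hence
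$c_j(T)=\sum_lc_l(\hat T)c_{j-l}(T_{\la_0})$. The hatted average of
$c_l(\hat T)$ in degree $n-rs$ vanishes for $l>2N(n-rs)$. So the sum
\eqref{chern} factors, and we obtain (ii).
\end{proof}

From now on $m=k\hbar$. The second expression for $\varphi$ shows that $Z_n$
then has no pole along $\hbar=0$.

\section{Estimates and Dependence on the Mass}
The terms of $Z_n$ have small denominators, even where their sum is regular. We
control them by averaging. Complex values of $\hbar$ are allowed in the next
lemma.

\begin{lemma}\label{bound}
Let $0<\delta<1/2$, $|k|\le1/\delta$, and $0<|\hbar|\le1/\delta$. Suppose that
on the set of $(a',\hbar')$ with $|a'-a|\le\delta$ and
$|\hbar'-\hbar|\le\delta|\hbar|$ the function $Z_n$ is holomorphic and
$|1+\hbar'|\ge\delta$. Then
\[
|Z_n(a,\hbar)|\le B_n:=\exp\bigl(C\sqrt n\,\log^2(n+2)\bigr),
\]
where $C$ depends only on $N$ and $\delta$.
\end{lemma}

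\begin{proof}
Put $\ell(z)=|z|^{-1}(1+|z|)^{-1}$. Since $|Q|\ge\delta$, we have
\[
\log|\varphi(E)|\le C|\hbar|\bigl(\ell(E)+\ell(E-Q)\bigr).
\]
Both $E_{ij}$ and $E_{ij}-Q$ have the form $a_i-a_j+l\hbar+p$ with integers $p$
and $|l|\le n+1$. If $i=j$, then $(l,p)\ne(0,0)$.

For given $i,j$, the boxes with a given arm and leg lie in rows of $\la^i$ of
distinct lengths. So there are at most $\sqrt{2n}$ of them. The number of terms
in $Z_n$ is at most $e^{C\sqrt n}$. Hence
\[
\log|Z_n|\le C\sqrt n\Bigl(1+|\hbar|\sum_{i,j}\sum_{|l|\le n+1}\sum_{p\in\Z}
\ell(a_i-a_j+l\hbar+p)\Bigr),
\]
where the terms with $i=j$ and $l=p=0$ are omitted.

The function $\sum_p\ell(z+p)$ is periodic, has singularities of type
$|z-p|^{-1}$, and is $O(|\Im z|^{-1})$ for $|\Im z|\ge1$. Its mean over any disc
of radius $r$ is therefore at most $Cr^{-1}\log(2+r)$. For $l\ne0$ we average
over $\hbar'$, so that $r=\delta|l\hbar|$. The contribution to the parentheses
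is at most $C|l|^{-1}\log(2+|l|)$. For $l=0$ we average over $a'$ and get a
bounded contribution. The lemma follows because $\log|Z_n|$ is plurisubharmonic.
\end{proof}

\begin{corollary}\label{conv}
For $\hbar>0$ the series $Z$ converges for $|q|<1$ and is bounded on $iV$. For
$0<\Re m<Q$ the integral $I$ converges. It is holomorphic in $\tau_1,\tau_2,k$
and real analytic in $\hbar$.
\end{corollary}

\begin{proof}
For $\hbar$ in a complex neighborhood of a positive number, $Z_n$ has no poles
with all $|\Re a_\al|<1$. So Lemma \ref{bound} applies uniformly on $iV$.
\end{proof}

\begin{lemma}\label{deg}
The coefficient of $q^n\hbar^j$ in the expansion of $H$ at $\hbar=0$ is a
polynomial in $k$ of degree at most $2j$.
\end{lemma}

\begin{proof}
First let $a$ and $m$ be generic and independent of $\hbar$. We show that
$\hbar\log Z$ is regular at $\hbar=0$. This is a form of the known
exponentiation of instanton sums, cf.\ \cite{NY,NO}.

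Let $n_{iy}$ be the number of parts of $\la^i$ equal to $y$, and let
$\mathbf n=(n_{iy})$. To a given order in $q$ only finitely many $n_{iy}$ occur.
Consider the boxes in a fixed column of these $n_{iy}$ rows. Their arm is
constant. For each $j$ their legs run over an interval $L_0\le L<L_1$, where
$L_0$ and $L_1$ are linear in $\mathbf n$.

The four linear factors of $\varphi(E_{ij})$ are functions of $(\hbar L,\hbar)$.
They are nonzero at the origin, with one exception: for $i=j$ and the last
column, the factors $Q-E$ have product $n_{iy}!\,\hbar^{n_{iy}}$. Summing the
logarithms of the other factors by Faulhaber's formula gives
\[
Z=\sum_{\mathbf n}e^{\Phi(\hbar\mathbf n,\hbar)/\hbar}
\prod_{i,y}\frac{z_{iy}^{\,n_{iy}}}{n_{iy}!\,\hbar^{n_{iy}}}.
\]
Here $z_{iy}$ is $q^y$ times a factor independent of $\hbar$, and $\Phi$ is a
power series of order at least two with $\Phi(0,\hbar)=0$.

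Regard the $z_{iy}$ as independent variables, replace $\Phi$ by $t\Phi$, and
write the sum as $e^{S_t/\hbar}$. With
$\theta=(z_{iy}\,\partial/\partial z_{iy})$ we have
\[
S_0=\sum z_{iy},\qquad \partial_tS_t=\Phi(\hbar\theta+\theta S_t,\hbar)\cdot1.
\]
The coefficient of $z^{\mathbf n}$ in this equation is a linear differential
equation for the corresponding coefficient of $S_t$. By induction on the degree,
its coefficients and its inhomogeneous term are regular at $\hbar=0$. Hence
$S_1=\hbar\log Z$ is regular.

Each $q$-coefficient of $\hbar\log Z$ is a polynomial in $m$. Putting
$m=k\hbar$, we find that the coefficient of $\hbar^j$ in $\log Z$, and hence in
$\log H$, has degree at most $j+1$ in $k$. For $k=0$ we have $\varphi=1$, so
$H=1$. For $k=1$ a corner box contributes the factor $\varphi(1)=0$, so again
$H=1$. Therefore the terms of $\log H$ with $j\le0$ vanish. Exponentiating gives
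the lemma.
\end{proof}

\section{Quasi-Invariants and the Baker--Akhiezer Function}
Call $a\in V_\C$ \emph{regular} if all $a_\al$ are at distance at least $c_0$
from $\Z$. Here $c_0>0$ is a small constant depending only on $N$. For small
$c_0$, every $a$ is the center of a circle $\{a+z\rho\mid|z|=r\}$, $r\le1$,
consisting of regular points.

In this section and the next, $k=u+1\ge2$ is an integer, $0<u\hbar<c_0/4$, and
$e^{2\pi i\hbar}$ is transcendental. An entire function $g$ on $V_\C$ is
\emph{quasi-invariant} if
\begin{equation}\label{qi}
g(a)=g(a-r\hbar\al)\quad\text{whenever}\quad
a_\al\in r\hbar+\Z,\quad\al\in R,\quad1\le r\le u.
\end{equation}
If $g$ is also antisymmetric under $W$, then it vanishes for $a_\al=r\hbar$,
$|r|\le u$. Introduce
\begin{gather*}
\chi(x)=x\prod_{r=1}^u\frac1{\Gm(r\hbar+x)\Gm(r\hbar-x)},\qquad
\E(a)=\prod_{\al\in R_+}\chi(a_\al),\\
\mathcal A(a)=\prod_{\al\in R}\prod_{r=1}^u\sin\pi(r\hbar+a_\al),\qquad
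\omega(a)=\prod_{\al\in R_+}(1+|a_\al|)^Me^{\pi u|\Im a_\al|}.
\end{gather*}
The functional equation of $\Upsilon$ gives
\begin{equation}\label{muint}
\mu=\mathrm{const}\cdot\E^2/\mathcal A.
\end{equation}
The reflection formula gives
\begin{equation}\label{refl}
\chi(x)=x\prod_{r=1}^u\frac{\Gm(1-r\hbar+x)}{\Gm(r\hbar+x)}\,
\frac{\sin\pi(r\hbar-x)}{\pi}.
\end{equation}
Note that $1+\sum_r(1-2r\hbar)=M$ and that $\chi$ is odd. By Stirling's formula,
$|\E|\le C\omega$ everywhere and $|\E|\ge c\,\omega$ at regular points.

For an entire function $g$ put $D_g(a)=e^{\pi i\tau(a,a)/\hbar}g(a)/\E(a)$. Let
$\|D_g\|$ be the supremum of $|D_g|$ over the regular points. Let $\G_\tau$ be
the space of antisymmetric quasi-invariant functions with $\|D_g\|<\infty$. The
maximum principle on the circles above gives
\begin{equation}\label{max}
|e^{\pi i\tau(a,a)/\hbar}g(a)|\le C\|D_g\|\,\omega(a),\qquad a\in V_\C,
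\end{equation}
with $C$ independent of $\tau$.

\begin{lemma}\label{inG}
The function $g_\tau(a)=\E(a)F(a,\tau)$ belongs to $\G_\tau$. Moreover,
$H(a,\tau)\to1$ when all $|\Im a_\al|\to\infty$.
\end{lemma}

\begin{proof}
If $r>u$, then $R_{rs}$ contains the factor $\varphi(1-u\hbar)=0$. By Theorem
\ref{poles}, $Z_n$ has only simple poles, at $a_\al=r\hbar+s$ with $r\le u$, and
$\E Z_n$ is entire. Lemma \ref{bound} applies uniformly at regular points. Thus
$H$ is bounded there and tends to $1$ as stated. By the maximum principle the
series $\sum q^n\E Z_n$ converges everywhere.

It remains to check \eqref{qi}. We have
\[
\frac{\chi(x)}{\chi(x-1)}=(-1)^u\prod_{r=0}^u\frac{x-r\hbar}{x-1+r\hbar},
\qquad\text{so}\qquad
\varphi(x)=\frac{\chi(x-1)\chi(x-\hbar)}{\chi(x)\chi(x-1-\hbar)}.
\]
Therefore the product $R_{rs}$ telescopes:
\[
R_{rs}(a)=\Psi(-r\hbar)\prod_{j\ne1}\Psi(a_1-a_j),\qquad
\Psi(z)=\frac{\chi(z+r\hbar)\chi(z+s)}{\chi(z)\chi(z+r\hbar+s)}.
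\]
Let $\al=e_2-e_1$, $r\le u$, $s\ge1$, and $a_\al=r\hbar+s+\delta$. The function
$\chi$ has simple zeros at $0$ and $-r\hbar$. Hence
\[
\Psi(-r\hbar)=\frac{\chi'(0)\chi(s-r\hbar)}{\chi'(-r\hbar)\chi(s)},\qquad
\Psi(-a_\al)=\frac{\chi(s)\chi'(-r\hbar)}{\chi(a_\al)\chi'(0)}\,(1+O(\delta)).
\]
Together with the factors for $j\ge3$, this gives
$R_{rs}=(1+O(\delta))\,\E(\hat a)/\E(a)$.

For $\delta=0$ we have $(\hat a,\hat a)=(a,a)-2rs\hbar$. So Theorem
\ref{poles}(ii) becomes $g_\tau(a)=g_\tau(\hat a)$. The other roots follow by
$W$-symmetry. The case $s\le-1$ is the relation for $-\al$ at the point
$\hat a$. For $s=0$ both sides vanish.
\end{proof}

\begin{lemma}\label{unique}
Let $\Im\tau$ be sufficiently large. If $g\in\G_\tau$ and $D_g$ tends to zero
along some sequence of regular points, then $g=0$.
\end{lemma}

\begin{proof}
Write $D=D_g$. Fix a regular $a$ and consider $D(a+ze_i)$ as a function of $z$.
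Its poles $z_\nu$ are simple. They occur at points $p=a+z_\nu e_i$ with
$p_\al=r\hbar+s$, where $\al=\pm(e_i-e_j)$, $1\le r\le u$, and $s\ge1$.

At such a point every $p_\beta$ with $\beta\ne\pm\al$ is at distance at least
$c_0/2$ from $\Z$. So $|\partial_z\E|\ge c\,\omega(p)$, by \eqref{refl}. With
$\hat p=p-r\hbar\al$, formulas \eqref{qi} and \eqref{max} give
\[
|e^{\pi i\tau(p,p)/\hbar}g(p)|
=|q|^{rs}\,|e^{\pi i\tau(\hat p,\hat p)/\hbar}g(\hat p)|
\le C|q|^{rs}\|D\|\,\omega(p).
\]
The residue $r_\nu$ is thus at most $C|q|^{rs}\|D\|$ in modulus.

The function $D(a+ze_i)-\sum_\nu r_\nu/(z-z_\nu)$ is entire. It is bounded where
$a+ze_i$ is regular, and the components of the remaining set are bounded. So it
is constant. For $|q|\le1/2$ and regular $a+ze_i$ we conclude that
\[
|D(a+ze_i)-D(a)|\le C|q|\,\|D\|.
\]

Any two regular points $a,a'$ are joined by $N$ such steps through regular
points: replace the coordinates $a_j$ one at a time by $a'_j+iT$, with $T$
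large. Letting $a'$ run over the given sequence, we get
$\|D\|\le NC|q|\,\|D\|$. Hence $D=0$ for small $q$.
\end{proof}

\begin{corollary}\label{even}
For all $k$ and $\hbar$ we have $H(-a,\tau)=H(a,\tau)$.
\end{corollary}

\begin{proof}
Under the assumptions of this section, apply Lemma \ref{unique} to
$\E(a)(F(a,\tau)-F(-a,\tau))$. The general case follows because the
$q$-coefficients of $H$ are rational in $\hbar$ and polynomial in $k$.
\end{proof}

\begin{thm}[{\cite{Ch}, see also \cite[Sect.~3]{CE}}]\label{BA}
There is a function
\[
\psi(a,a')=e^{2\pi i(a,a')/\hbar}K(a,a'),\qquad
K(a,a')=\sum_{\nu,\nu'}c_{\nu\nu'}\,e^{2\pi i((\nu,a)+(\nu',a'))},
\]
where $\nu,\nu'$ run over a finite subset of the convex hull of the orbit
$W(u\rho)$, with the following properties. It is quasi-invariant in $a$. It
satisfies $\psi(a,a')=\psi(a',a)=\psi(va,va')$ for $v\in W$. The coefficient
$c_{-u\rho,-u\rho}$ is nonzero.
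\end{thm}

This is the Baker--Akhiezer eigenfunction of the Macdonald operators with base
$e^{2\pi i\hbar}$. Its antisymmetrization specializes, up to an explicit factor,
to the Macdonald polynomials with $t=e^{2\pi ik\hbar}$ \cite{Ch}.

\begin{example}
For $N=k=2$ one can take
\[
K(a,a')=e^{\pi ia_\al}\sin\pi(\hbar-a'_\al)+e^{-\pi ia_\al}\sin\pi(\hbar+a'_\al).
\]
\end{example}

\section{Identification of the Modular Kernel with the Baker--Akhiezer Function}
For $g\in\G_\tau$ define
\[
\F g(a')=\int_{iV}\psi(a,a')\,\frac{g(a)}{\mathcal A(a)}\,da.
\]
By Theorem \ref{BA}, the function $\F g$ is entire, antisymmetric, and
quasi-invariant.

\begin{lemma}\label{shift}
The contour $iV$ may be replaced by $\xi+iV$ for any regular $\xi\in V$.
\end{lemma}

\begin{proof}
The integrand $f$ decays like a Gaussian in the imaginary directions. Its poles
lie on the hyperplanes $a_\al=s\pm r\hbar$, where $1\le r\le u$ and $s\in\Z$.
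Those with $s=0$ are cancelled by zeros of $g$. So the lemma holds for $\xi$ in
the fundamental alcove. The regular points of an alcove form a convex set, so
the integral depends only on the alcove containing $\xi$.

Let two alcoves be exchanged by the reflection $\iota$ in their common wall
$a_\al=s$. Since $c_0$ is small, we can choose a regular $\xi$ in one of them so
that, on the segment from $\xi$ to $\iota\xi$, the roots other than $\pm\al$
stay at distance at least $c_0$ from $\Z$.

We have $\mathcal A\circ\iota=\mathcal A$. On the hyperplane $a_\al=s\pm r\hbar$
the reflection acts as translation by $\mp r\hbar\al$, so $\psi g$ is
$\iota$-invariant there. Hence $f-f\circ\iota$ is holomorphic over the segment,
and its integrals over $\xi+iV$ and $\iota\xi+iV$ are equal. The substitution
$a\mapsto\iota a$ shows that they are also opposite. Thus they vanish, which
means that $f$ has the same integral over both contours.
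\end{proof}

\begin{thm}\label{kernel}
There is a constant $\kappa\ne0$, depending only on $N,k,\hbar$, such that
\[
\E(a')F\Bigl(a',-\frac1\tau\Bigr)=\kappa\,(-i\tau)^w
\int_{iV}\psi(a,a')\,\E(a)F(a,\tau)\,\frac{da}{\mathcal A(a)}.
\]
\end{thm}

\begin{proof}
Choose a regular $\xi$ at bounded distance from $\Re(a'/\tau)$. On $\xi+iV$
write $a=a'/\tau+v$. Then $v=v_0+iy$ with $v_0$ bounded and $y\in V$. By Lemma
\ref{shift},
\begin{equation}\label{saddle}
e^{-\pi i(a',a')/\tau\hbar}\,\F g_\tau(a')=
\int_V\frac{K(a,a')\E(a)H(a,\tau)}{\mathcal A(a)}\;
e^{-\pi i\tau(v,v)/\hbar}\,dy.
\end{equation}
Put $n(a)=\pi u\sum_{\al\in R_+}|\Im a_\al|$. On the contour we have
$|K|\le Ce^{n(a)+n(a')}$, $|\mathcal A|\ge c\,e^{2n(a)}$, and
$|\E H|\le C\omega(a)$. So the fraction in \eqref{saddle} is at most
$C(1+|y|)^C\omega(a')$ in modulus. This shows that $\F g_\tau\in\G_{-1/\tau}$.

Now let $a'=t\zeta\rho$, where $\arg\tau<\arg\zeta<\pi$ and $t\to+\infty$. For
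fixed $y$ and $\al\in R_+$, both $\Im a'_\al$ and $\Im a_\al$ tend to $+\infty$.
By Theorem \ref{BA} and \eqref{refl},
\begin{gather*}
K(a,a')\sim c_1e^{-2\pi iu(\rho,a+a')},\qquad
\mathcal A(a)\sim c_2e^{-4\pi iu(\rho,a)},\\
\E(a)\sim c_3e^{-2\pi iu(\rho,a)}\prod_{\al\in R_+}a_\al^M,
\end{gather*}
with nonzero constants independent of $\tau$. The last formula also holds for
$a'$, and $H\to1$. Hence the fraction in \eqref{saddle} is asymptotic to a
nonzero constant times $\tau^{-dM}\E(a')$.

The Gaussian integral equals $(\hbar/(-i\tau))^{(N-1)/2}$ for every $v_0$. By
dominated convergence, the right hand side of \eqref{saddle} is asymptotic to
$\kappa^{-1}(-i\tau)^{-w}\E(a')$, with $\kappa$ independent of $\tau$.

Thus $g_{-1/\tau}-\kappa(-i\tau)^w\F g_\tau$ satisfies the assumptions of Lemma
\ref{unique} when $\Im(-1/\tau)$ is large. It vanishes for such $\tau$, and for
all $\tau$ by analyticity.
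\end{proof}

\begin{corollary}\label{integer}
The relation \eqref{mod} holds for the $k$ and $\hbar$ of this section.
\end{corollary}

\begin{proof}
Integrate
$\psi(a,a')g_{\tau_1}(a)g_{\tau_2}(a')/\mathcal A(a)\mathcal A(a')$ over
$iV\times iV$ in the two possible orders. The symmetry of $\psi$, Theorem
\ref{kernel}, and \eqref{muint} give
\[
(-i\tau_1)^{-w}I(-1/\tau_1,\tau_2)=(-i\tau_2)^{-w}I(\tau_1,-1/\tau_2).
\]
Now replace $\tau_2$ by $-1/\tau_2$.
\end{proof}

\section{Asymptotic Expansion of the Partition Function}
Fix a real $k>0$ and points $\tau_1,\tau_2$ on the positive imaginary axis. Put
$\sigma=-i(\tau_1+\tau_2)>0$. We let $\hbar$ vary in the sector
\[
\Sigma=\{0<|\hbar|<\hbar_0,\ |\arg\hbar|<3\pi/5\},
\]
where $\hbar_0$ is small. Its opening is greater than $\pi$. Constants may
depend on $k,\tau_1,\tau_2$.

Write $a=\sqrt\hbar\,x$ and consider the tube in which
$|\Re x_\al|\le|\hbar|^{-1/2}/4$ for all $\al$. It contains the ball
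$|a|\le1/8$. We continue $G$ to $\hbar\in\Sigma$ by integrating in \eqref{G}
along the ray $\arg t=-\frac12\arg\hbar$. Define
\[
U(a,\hbar)=\sigma^{dk(1-k)\hbar}\,G(a)H(a,\tau_1)H(a,\tau_2).
\]

\begin{lemma}\label{gevrey}
In the tube, $U$ is holomorphic and $|U|\le C(1+|a|)^C$. For $|a|\le1/8$ and all
$l\ge0$,
\begin{equation}\label{gev}
\Bigl|U(a,\hbar)-\sum_{j<l}U_j(a)\hbar^j\Bigr|\le C\,(Cl|\hbar|)^l.
\end{equation}
The functions $U_j$ are holomorphic, even, and $W$-invariant. Their Taylor
coefficients are polynomials in $k$.
\end{lemma}

\begin{proof}
Estimates of the form \eqref{gev} are preserved by products and by
exponentiation \cite{Ba}. So it is enough to treat $\log G$ and $Z$.

On the ray of integration, $|e^t|\ge e^{|t|/2}$ and
$|\cosh(a_\al t)|\le e^{|t|/4}$. The Taylor coefficients $h_j$ of $h$ are
polynomials in $k$, and $h_0=0$. For $l\ge1$ we have on this ray
\[
\Bigl|h(\hbar t)-\sum_{j<l}h_j(\hbar t)^j\Bigr|
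\le C^l|\hbar t|^le^{C|\hbar t|}.
\]
Substitution in \eqref{G} gives $|\log G|\le C\log(2+|a|)$ in the tube, and
\eqref{gev} for $\log G$.

The poles of $Z_n$ have $x_\al=\pm(r\sqrt\hbar+s/\sqrt\hbar)$, so that
$|\Re x_\al|>|\hbar|^{-1/2}/2$. By Lemma \ref{bound}, $|Z_n|\le B_n$ in the
tube. Moreover, $Z_n$ is holomorphic for $|a_\al|\le1/2$ and $|\hbar|\le1/4n$.
Lemma \ref{bound} gives $|Z_n|\le B_n$ for $|a|\le1/8$ and $|\hbar|=1/8n$. So
the $j$th Taylor coefficient of $Z_n$ in $\hbar$ is at most $B_n(8n)^j$.

For $\hbar\in\Sigma$ the remainder after $l$ terms is at most
$(l+2)B_n(16n|\hbar|)^l$. Indeed, for $|\hbar|\le1/16n$ we sum the tail of the
series, and otherwise we estimate $Z_n$ and the first $l$ terms separately.
Since $\sum_n|q|^nB_nn^l\le C(Cl)^l$, we get \eqref{gev} for $Z$.

By Lemma \ref{deg}, each Taylor coefficient of $H$ is a convergent series of
polynomials in $k$ of bounded degree. It is therefore a polynomial. Evenness is
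Corollary \ref{even}.
\end{proof}

The measure \eqref{mu} has no expansion in $\hbar$ which is uniform near the
walls $x_\al=0$. We move the contour away from them. Put
\[
\Delta(x)=\prod_{\al\in R_+}x_\al,\qquad
\beta(z)=z^{1-2k}\frac{\Gm(z+k)}{\Gm(z+1-k)},\qquad
\gamma(k)=\prod_{j=1}^N\frac{\sin\pi jk}{\sin\pi k}.
\]
Note that $\gamma(k)\ne0$ if $k$ is an integer or is irrational. Define
\begin{gather*}
\mathcal U(x,\hbar)=U(\sqrt\hbar\,x,\hbar)
\prod_{\al\in R_+}\beta(x_\al/\sqrt\hbar),\\
J(\tau_1,\tau_2)=\sigma^{\frac{N-1}2+dk}\int_{\rho+iV}
\Delta(x)^{2k}\,\mathcal U(x,\hbar)\,e^{\pi\sigma(x,x)}\,dx .
\end{gather*}
The function $J$ is holomorphic in $\hbar\in\Sigma$.

\begin{lemma}\label{JI}
For positive $\hbar\in\Sigma$, the function $J(\tau_1,\tau_2)$ equals
$\gamma(k)\,\sigma^wI(\tau_1,\tau_2)$ times a nonzero factor independent of
$\tau_1,\tau_2$.
\end{lemma}

\begin{proof}
Put $z=x/\sqrt\hbar=a/\hbar$. By the reflection formula,
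\[
\prod_{\al\in R_+}z_\al^{2k}\beta(z_\al)=
\prod_{\al\in R}\frac{\Gm(k+z_\al)}{\Gm(z_\al)}
\prod_{\al\in R_+}\frac{\sin\pi(z_\al-k)}{\sin\pi z_\al}.
\]
The left hand side is holomorphic for $\Re z_\al>-k$, so we may move the contour
to $iV$. Now average over $W$. The sum over $W$ of the last product is
$\gamma(k)$ \cite[III, (1.4)]{M}, and the other factors are invariant. Finally,
$w=\frac{N-1}2+dk+dk(1-k)\hbar$.
\end{proof}

Put $\mathfrak m(s)=\int_{\rho+iV}\Delta(x)^{2s}e^{\pi(x,x)}dx$. If $s$ is a
non-negative integer, the contour can be moved to $iV$, where the integrand has
constant sign. So $\mathfrak m(s)\ne0$ for such $s$.

\begin{proposition}\label{expansion}
There are polynomials $P_j(k)$, depending on $\tau_1,\tau_2$, such that for
$\hbar\in\Sigma$ and $1\le n\le(16N^2|\hbar|)^{-1}$,
\[
\Bigl|J(\tau_1,\tau_2)-\sum_{j<n}\mathfrak m(k-j)P_j(k)\,\hbar^j\Bigr|
\le C\,(Cn|\hbar|)^n .
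\]
\end{proposition}

\begin{proof}
Move the contour to $\sqrt n\,\rho+iV$, which lies in the tube. On it,
$|x|^2\ge n/2$ and $|x_\al|\ge\sqrt n$. We claim that every factor $f$ of
$\mathcal U$ has an expansion $\sum f_j(x)\hbar^j$ such that, for
$0\le l\le n$,
\begin{equation}\label{prop}
|f_l(x)|\le C(C|x|^2)^l,\qquad
\Bigl|f-\sum_{j<l}f_j\hbar^j\Bigr|\le C|x|^C(C|x|^2|\hbar|)^l,
\end{equation}
with constants independent of $n$.

Stirling's series for $\beta$ contains only even powers of $z^{-1}$, because the
Bernoulli polynomials satisfy $B_j(1-k)=(-1)^jB_j(k)$. Its coefficients are
polynomials in $k$. For $|\arg z|\le4\pi/5$ and $|z|\ge1$, the remainder after
$l$ terms is at most $C(Cl/|z|)^{2l}$. With $z=x_\al/\sqrt\hbar$ this gives
\eqref{prop}.

For $U(\sqrt\hbar\,x,\hbar)$, expand each $U_j$ into homogeneous polynomials of
even degree. By \eqref{gev}, $|U_j|\le C(Cj)^j$. Cauchy's estimates give the
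first inequality in \eqref{prop}, and also the second one when $|a|\le1/16$. If
$|a|>1/16$, then $|x|^2|\hbar|>1/256$, and the second inequality follows from
the first and from the growth bound of Lemma \ref{gevrey}.

Property \eqref{prop} is preserved by products, so it holds for $\mathcal U$. On
the contour, $|e^{\pi\sigma(x,x)}|\le C^ne^{-\pi\sigma|\Im x|^2}$. Hence the
remainder with $l=n$ contributes at most $C(Cn|\hbar|)^n$ to $J$.

The coefficient of $\hbar^j$ in $\mathcal U$ has the form $f(x)\Delta(x)^{-2j}$.
Here $f$ is a $W$-invariant polynomial whose coefficients are polynomials in
$k$. Its integral does not depend on $n$. If $f$ is invariant and homogeneous,
then
\[
L_sf=\nabla^2f+2s\sum_{\al\in R_+}x_\al^{-1}\partial_\al f
\]
is an invariant polynomial of lower degree. Integration by parts gives
\[
\int\Delta^{2s}(L_sf)\,e^{\pi\sigma(x,x)}dx=
-2\pi\sigma\deg f\int\Delta^{2s}f\,e^{\pi\sigma(x,x)}dx.
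\]
By induction on the degree, the last integral equals
$\sigma^{-\frac{N-1}2-ds}\,\mathfrak m(s)$ times a polynomial in $s$. Taking
$s=k-j$ finishes the proof.
\end{proof}

\section{Representation of the Modular Group}
\begin{thm}\label{main}
Let $N\ge2$, $\hbar>0$, and $0<\Re m<1+\hbar$. For all $\tau_1,\tau_2$ in the
upper half plane,
\[
I\Bigl(-\frac1{\tau_1},-\frac1{\tau_2}\Bigr)
=(-i\tau_1)^w(-i\tau_2)^w\,I(\tau_1,\tau_2).
\]
In particular, $(\Im\tau)^wI(\tau,-\bar\tau)$ is invariant under
$\mathrm{SL}(2,\Z)$.
\end{thm}

\begin{proof}
Let $\tau_1,\tau_2$ be imaginary and $k>0$. The substitution
$\tau_j\mapsto-1/\tau_j$ divides $\sigma$ by $(-i\tau_1)(-i\tau_2)$. Put
\[
\mathcal D(\hbar)=J(-1/\tau_1,-1/\tau_2)-J(\tau_1,\tau_2).
\]
By Lemma \ref{JI}, if $\gamma(k)\ne0$, then \eqref{mod} for a small $\hbar>0$ is
equivalent to $\mathcal D(\hbar)=0$.

By Proposition \ref{expansion}, the coefficient of $\hbar^j$ in the expansion of
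$\mathcal D$ is $\mathfrak m(k-j)$ times a polynomial in $k$. If $k\ge2$ is an
integer, then $\mathcal D$ vanishes along a sequence $\hbar\to0$, by Corollary
\ref{integer}. So this polynomial vanishes at all integers $k\ge\max(j,2)$, and
hence it is zero. Therefore, for every $k>0$,
\[
|\mathcal D(\hbar)|\le C(Cn|\hbar|)^n,\qquad 1\le n\le(16N^2|\hbar|)^{-1}.
\]

Take $n=\lfloor\delta/|\hbar|\rfloor$ with $\delta$ small. We obtain
$|\mathcal D(\hbar)|\le Ce^{-c/|\hbar|}$ as $\hbar\to0$ in $\Sigma$. By Watson's
theorem \cite{Ba}, a holomorphic function with such decay in a sector of opening
greater than $\pi$ vanishes identically.

This proves \eqref{mod} for irrational $k>0$ and small $\hbar>0$. By Corollary
\ref{conv}, it extends first to all $\hbar$ with $(k-1)\hbar<1$, and then to all
admissible $k,\tau_1,\tau_2$. The last statement follows because
$I(\tau_1+1,\tau_2-1)=I(\tau_1,\tau_2)$.
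\end{proof}

For real $m\in(0,Q)$ the measure $\mu$ is positive. Let $\mathcal H$ be the
closed span of the blocks $F_\tau=F(\cdot,\tau)$ in $L^2(iV,\mu\,da)$.

\begin{corollary}
The formulas
\[
TF_\tau=F_{\tau+1},\qquad SF_\tau=(-i\tau)^{-w}F_{-1/\tau}
\]
define a projective unitary representation of the modular group in $\mathcal H$.
\end{corollary}

\begin{proof}
The scalar product of $F_{\tau_1}$ and $F_{\tau_2}$ is
$I(\tau_1,-\bar\tau_2)$. By Theorem \ref{main}, both maps preserve it, so they
extend to unitary operators. The operators $S^2$ and $(ST)^3$ multiply $F_\tau$
by holomorphic functions of $\tau$. These functions have modulus one and are
therefore constant.
\end{proof}

\begin{example}
For $k=1$ we have $H=1$, and $\mu$ is proportional to $\Delta(a)^2$. Then
$I(\tau,-\bar\tau)$ is the Gaussian matrix integral of the $\mathcal N=4$
theory. It is proportional to $(\Im\tau)^{-(N^2-1)/2}$, and indeed
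$w=(N^2-1)/2$.
\end{example}

\begin{remark}
For the parameters of Sect.~6, the operator $S$ is the restriction of the
integral operator of Theorem \ref{kernel}. For non-integer $k$ the
Baker--Akhiezer function is expected to be replaced by the eigenfunction of the
hyperbolic Ruijsenaars system \cite{HLP,BKK}. We do not prove this
identification, and Theorem \ref{main} does not depend on it.
\end{remark}

\begin{thebibliography}{BGKRX}
\bibitem[AGT]{AGT} L. Alday, D. Gaiotto, Y. Tachikawa, \emph{Liouville
correlation functions from four-dimensional gauge theories}, Lett. Math. Phys.
91 (2010).
\bibitem[Ba]{Ba} W. Balser, \emph{Formal power series and linear systems of
meromorphic ordinary differential equations}, Springer, 2000.
\bibitem[BGKRX]{BGKRX} G. Baverez, C. Guillarmou, A. Kupiainen, R. Rhodes,
Y. Xie, \emph{Virasoro conformal blocks and modular functor from Liouville CFT},
arXiv:2610.03540.
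\bibitem[BFFLM]{BFFLM} M. Bill\'o, M. Frau, F. Fucito, A. Lerda, J. F. Morales,
\emph{S-duality and the prepotential of $\mathcal N=2^*$ theories (I): the ADE
algebras}, JHEP 11 (2015).
\bibitem[BKK]{BKK} M. Bullimore, H.-C. Kim, P. Koroteev, \emph{Defects and
quantum Seiberg--Witten geometry}, JHEP 05 (2015).
\bibitem[CO]{CO} E. Carlsson, A. Okounkov, \emph{Exts and vertex operators},
Duke Math. J. 161 (2012).
\bibitem[Ch]{Ch} O. Chalykh, \emph{Macdonald polynomials and algebraic
integrability}, Adv. Math. 166 (2002).
\bibitem[CE]{CE} O. Chalykh, P. Etingof, \emph{Orthogonality relations and
Cherednik identities for multivariable Baker--Akhiezer functions}, Adv. Math.
238 (2013).
\bibitem[FL]{FL} V. Fateev, A. Litvinov, \emph{On AGT conjecture}, JHEP 02
(2010).
\bibitem[FM]{FM} G. Felder, M. M\"uller-Lennert, \emph{Analyticity of Nekrasov
partition functions}, Comm. Math. Phys. 364 (2018).
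\bibitem[FSV]{FSV} G. Felder, L. Stevens, A. Varchenko, \emph{Modular
transformations of the elliptic hypergeometric functions, Macdonald polynomials,
and the shift operator}, Moscow Math. J. 3 (2003).
\bibitem[GKRV]{GKRV} C. Guillarmou, A. Kupiainen, R. Rhodes, V. Vargas,
\emph{Segal's axioms and bootstrap for Liouville theory}, arXiv:2112.14859.
\bibitem[HJS]{HJS} L. Hadasz, Z. Jask\'olski, P. Suchanek, \emph{Modular
bootstrap in Liouville field theory}, Phys. Lett. B 685 (2010).
\bibitem[HH]{HH} N. Hama, K. Hosomichi, \emph{Seiberg--Witten theories on
ellipsoids}, JHEP 09 (2012).
\bibitem[HLP]{HLP} K. Hosomichi, S. Lee, J. Park, \emph{AGT on the S-duality
wall}, JHEP 12 (2010).
\bibitem[K]{K} A. Kirillov, Jr., \emph{On an inner product in modular tensor
categories}, J. Amer. Math. Soc. 9 (1996).
\bibitem[LF]{LF} B. Le Floch, \emph{Convergence of Nekrasov instanton sum with
adjoint matter}, preprint, 2026.
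\bibitem[M]{M} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials},
2nd ed., Oxford, 1995.
\bibitem[NY]{NY} H. Nakajima, K. Yoshioka, \emph{Instanton counting on blowup.
I}, Invent. Math. 162 (2005).
\bibitem[N1]{N1} N. Nekrasov, \emph{Seiberg--Witten prepotential from instanton
counting}, Adv. Theor. Math. Phys. 7 (2003).
\bibitem[N2]{N2} N. Nekrasov, \emph{BPS/CFT correspondence: non-perturbative
Dyson--Schwinger equations and $qq$-characters}, JHEP 03 (2016).
\bibitem[NO]{NO} N. Nekrasov, A. Okounkov, \emph{Seiberg--Witten theory and
random partitions}, Progr. Math. 244 (2006).
\bibitem[Ne]{Ne} N. Nemkov, \emph{Analytic properties of the Virasoro modular
kernel}, Eur. Phys. J. C 77 (2017).
\bibitem[P]{P} V. Pestun, \emph{Localization of gauge theory on a four-sphere
and supersymmetric Wilson loops}, Comm. Math. Phys. 313 (2012).
\bibitem[Po]{Po} R. Poghossian, \emph{Recursion relations in CFT and
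$\mathcal N=2$ SYM theory}, JHEP 12 (2009).
\bibitem[SB]{SB} E. Sysoeva, A. Bykov, \emph{Recurrence relation for instanton
partition function in $SU(N)$ gauge theory}, JHEP 03 (2023).
\bibitem[Wy]{Wy} N. Wyllard, \emph{$A_{N-1}$ conformal Toda field theory
correlation functions from conformal $\mathcal N=2$ $SU(N)$ quiver gauge
theories}, JHEP 11 (2009).
\end{thebibliography}
\end{document}
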